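\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{fact}{Fact}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\HS}{\textsc{$d$-Hitting Set}}
\newcommand{\VC}{\textsc{Vertex Cover}}
\newcommand{\BDD}{\textsc{Bounded-Degree Deletion}}
\newcommand{\collapse}{\ensuremath{\mathrm{NP}\subseteq\mathrm{coNP/poly}}}
\newcommand{\UNSAT}{\mathrm{UNSAT}}
\newcommand{\SD}{\operatorname{SD}}
\newcommand{\dep}{\operatorname{dep}}
\newcommand{\key}{\operatorname{key}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}

\title{A Tight Size Bound for Approximate Hitting Set Kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Nemhauser--Trotter theorem gives both an approximation algorithm and a
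problem kernel for \VC{}. We ask whether the two can be traded against each
other: does a small loss in solution quality buy a kernel of smaller polynomial
size? For \HS{} with $d\ge 3$ the answer is no. There is a constant
$\eps_d>0$ such that, for every $\delta>0$, the problem has no
$(1+\eps_d)$-approximate kernel of size $O(k^{d-\delta})$ unless \collapse.
The exponent matches that of the exact sunflower kernel. The bound also holds for
randomized kernels and for compressions into arbitrary problems.

For \VC{} and \BDD{} we obtain the tight exponent~$2$ at ratio
$1+1/\mathrm{polylog}\,k$. Under a slightly stronger assumption, we also obtain a
superlinear bound at a constant ratio. The proofs hide one induced matching of a
dense hypergraph from the reduction algorithm and then force the lifting
algorithm to solve many independent instances placed on that matching.
\end{abstract}

\section{Introduction}

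The local optimization theorem of Nemhauser and Trotter~\cite{NT75} reduces
\VC{} to an induced subgraph in which every solution contains at least half of
the vertices. Taking all these vertices gives a factor-$2$ approximation.
Keeping the subgraph gives a kernel with $2k$ vertices~\cite{CKJ01}. Fellows,
Guo, Moser, and Niedermeier~\cite{FGMN09} extended this kind of data reduction
to \BDD{}, and Xiao~\cite{Xiao17} established a linear vertex bound for every
fixed degree. These problems are special cases of \HS{}, which has a factor-$d$
approximation and a kernel with $O(k^d)$ sets~\cite{FG06}. The number of
vertices in such a kernel can be made nearly linear with the help of
randomization~\cite{SX26}. The total size, however, is subject to the following
barrier.

\medskip\noindent\textbf{Dell--van Melkebeek Theorem~\cite{DvM14}.}
\emph{Let $d\ge2$ and $\delta>0$. Unless \collapse, \HS{} has no exact kernel of
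size $O(k^{d-\delta})$.}

\medskip\noindent
Thus one can lose a factor of~$d$ and keep nothing of the instance, or lose
nothing and keep about $k^d$ sets. We show that for $d\ge 3$ the barrier
remains in place when a sufficiently small constant factor may be lost.

\paragraph{Motivation.}
The guarantee of an exact kernel says nothing about approximate solutions of the
reduced instance. To remedy this, Lokshtanov, Panolan, Ramanujan, and
Saurabh~\cite{LPRS17} introduced \emph{approximate} (or \emph{lossy})
\emph{kernels}, which come with an algorithm that lifts solutions back to the
input. Approximate kernels of polynomial size exist for several problems without
exact polynomial kernels. It is natural to ask whether approximation also
improves kernels that are already polynomial; see the survey~\cite{FKLM20}.

Fomin, Le, Lokshtanov, Saurabh, Thomass\'e, and Zehavi~\cite{FLLSTZ23} studied
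this question for \HS{}. They obtained approximate kernels with a linear number
of vertices. They also obtained ratios below~$d$ with calls of size
$O(k^{1+\delta})$ to an exact solver, provided that several calls may be made
\emph{adaptively}. They left open whether an approximate kernel, which makes one
call, can beat size $O(k^d)$. The proof of Dell and van Melkebeek does not
settle this. In their instances, the optima of yes- and no-instances differ by a
vanishing fraction, and an approximate kernel may ignore that difference.

\paragraph{Our results.}
The main theorem answers this question for all ratios close to~$1$.

\begin{theorem}[Main theorem]\label{thm:main}
For every $d\ge3$ there is an $\eps_d>0$ such that the following holds for every
$\delta>0$. Unless \collapse, \HS{} has no $(1+\eps_d)$-approximate kernel of
size $O(k^{d-\delta})$.
\end{theorem}

The constant $\eps_d$ does not depend on~$\delta$. For graphs we prove two weaker
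statements.

\begin{theorem}\label{thm:graphs}
Let $\Pi$ be \VC{}, or \BDD{} with any fixed degree bound.
\begin{enumerate}
\item For every $\delta>0$ there is an $A$ such that $\Pi$ has no
$(1+(\log k)^{-A})$-approximate kernel of size $O(k^{2-\delta})$ unless
\collapse.
\item There are constants $\eps,c>0$ such that $\Pi$ has no
$(1+\eps)$-approximate kernel of size $O(k^{1+c/\log\log k})$ unless
unsatisfiability of instances of length~$s$ has nondeterministic circuits of size
$s^{O(\log\log s)}$.
\end{enumerate}
\end{theorem}

Part~1 rules out schemes of size $(1/\eps)^{O(1)}k^{2-\delta}$ whose running time
is polynomial in the input size and in $1/\eps$. Part~2 rules out size
$k\,\mathrm{polylog}\,k$ at a fixed ratio. We do not settle whether \VC{} has
subquadratic kernels for every \emph{fixed} ratio above~$1$.

Both theorems hold for randomized kernels. They also hold if the reduced
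instance belongs to an arbitrary problem, and for any number of nonadaptive
calls whose total size obeys the stated bound.

Several ingredients have earlier sources. Hiding one induced matching of a
Ruzsa--Szemer\'edi graph~\cite{RS78} from the sender of a message is the method
of Goel, Kapralov, and Khanna~\cite{GKK12} for streaming lower bounds. A
connection between these graphs and lossy protocols appears, on the algorithmic
side, in~\cite{FLLSTZ23}. Our use of minimax and statistical distance follows
Drucker~\cite{Dru15}; see also Dell~\cite{Dell16}. Lemma~\ref{lem:much} is in the
spirit of Drucker's nondeterministic direct product reductions~\cite{Dru13}. The
constructions in Section~\ref{sec:systems} build on those of
Behrend~\cite{Beh46}, Fischer et al.~\cite{FLNRRS02}, and Alon, Moitra, and
Sudakov~\cite{AMS13}. The obstacle specific to our setting is that both
algorithms of a kernel see the entire input. The matching must therefore be
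hidden computationally, and we must show that a short query cannot enable the
lifting algorithm to solve the instances placed on it.

\section{Preliminaries}

Logarithms are binary, and $[m]=\{1,\dots,m\}$. A hypergraph has \emph{rank}~$d$
if all its edges are nonempty and have at most $d$ vertices. We study the
following problem for fixed~$d$.

\begin{quote}
\HS\\
\textbf{Input:} A hypergraph $H$ of rank $d$ and an integer $k$.\\
\textbf{Task:} Find a \emph{hitting set} $S$, that is, a vertex set meeting
every edge, that minimizes $\min\{|S|,k+1\}$.
\end{quote}

\noindent
The case $d=2$ is \VC{}. The complement of a hitting set is an \emph{independent
set}, and $\tau(H)$ is the minimum size of a hitting set. In \BDD{} one deletes
vertices from a graph so that all remaining degrees are at most a fixed
bound~$\Delta$. The objective is capped at $k+1$ in the same way.

An \emph{$\alpha$-approximate kernel} of size $f(k)$ consists of two
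polynomial-time algorithms~\cite{LPRS17}. The first maps an instance with
parameter $k$ to an instance of at most $f(k)$ bits. The second receives both
instances and a $\beta$-approximate solution of the reduced one, and returns an
$\alpha\beta$-approximate solution of the original one. A randomized kernel has
to meet this guarantee with probability at least $2/3$ on every input. We prove
our bounds in a more general model.

\begin{definition}
A \emph{one-query algorithm} receives a hypergraph $H$ with $N$ vertices and
random coins~$\rho$. It computes a \emph{query} $Q\in\{0,1\}^{\ell(N)}$, receives
an answer that is a fixed but arbitrary function of~$Q$, and outputs a vertex
set. Its running time, including the time to read the answer, is polynomial. It
has \emph{ratio}~$\alpha$ if, for every~$H$, the output is a hitting set of size
at most $\alpha\,\tau(H)$ with probability at least $399/400$.
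\end{definition}

An $\alpha(k)$-approximate kernel of size $f(k)$ gives a one-query algorithm with
ratio $\alpha(N)$ and $\ell(N)=O(f(N))$. Set $k=N$, and let the answer be an
optimal solution of the reduced instance. To reach the required success
probability, run a constant number of independent copies in parallel and return
the smallest hitting set found.

Boolean circuits are encoded as bit strings, and $\UNSAT_s$ is the set of strings
of length~$s$ that encode unsatisfiable circuits. A nondeterministic circuit
accepts an input if it outputs~$1$ for some value of its auxiliary inputs. If
$\UNSAT_s$ has nondeterministic circuits of size $s^{O(1)}$ for all large~$s$,
then \collapse. We write $\SD$ for statistical (total variation) distance.

We use three known results. The first is the PCP theorem for 3-SAT, followed by
the usual reduction to independent set. Repeating the formula and adding trivial
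clauses makes the number of clauses depend only on the size bound.

\begin{fact}[\cite{AS98,ALMSS98}]\label{fact:pcp}
There is a constant $\eps_0\in(0,1)$ with the following property. For every size
bound $S$ there are an integer $M$ with $S\le M\le S^{O(1)}$ and a map, computable
in time $S^{O(1)}$, from circuits $x$ of size at most $S$ to graphs $\Gamma(x)$
on $[M]\times[3]$. Every \emph{row} $\{p\}\times[3]$ is a clique of $\Gamma(x)$.
If $x$ is satisfiable, then $\Gamma(x)$ has an independent set of size~$M$.
Otherwise, its independent sets have size at most $(1-\eps_0)M$.
\end{fact}

The other two results concern Arthur--Merlin protocols. We state them in the
form obtained from $\mathrm{AM}\subseteq\mathrm{NP/poly}$.

\begin{fact}[\cite{GS86}]\label{fact:gs}
Let $C(x,z)$ be a circuit, let $h(x)=|\{z:C(x,z)=1\}|$, and let $\kappa$ be an
integer. There is a nondeterministic circuit of size $|C|^{O(1)}$ that accepts
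$x$ if $h(x)\ge2^\kappa$ and rejects $x$ if $h(x)\le2^{\kappa-1}$.
\end{fact}

\begin{fact}[\cite{SV03}; see also {\cite[Theorem~5]{Dell16}}]\label{fact:sd}
Fix constants $\beta_0,\beta_1\in(0,1)$ with $\beta_0<\beta_1^2$. There are
nondeterministic circuits of polynomial size that, given two sampling circuits,
accept if the sampled distributions have distance at most~$\beta_0$, and reject
if they have distance at least~$\beta_1$.
\end{fact}

Finally, we need a standard consequence of the minimax theorem. For a
distribution $\mu$, let $\mu(D)$ be the probability that the circuit $D$ accepts
a sample from~$\mu$.

\begin{lemma}\label{lem:minimax}
Let $\theta\in(0,1)$ and let $Z$ be an integer. Either $\UNSAT_s$ has a
nondeterministic circuit of size $(Zs/\theta)^{O(1)}$, or there are distributions
$\mu_0$ on unsatisfiable and $\mu_1$ on satisfiable strings of length~$s$ such
that $\mu_0(D)-\mu_1(D)\le\theta$ for every nondeterministic circuit $D$ of size
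at most~$Z$.
\end{lemma}

\begin{proof}
We may assume that both kinds of strings exist. One player chooses $D$, the other
chooses an unsatisfiable $x_0$ and a satisfiable~$x_1$, and the payoff is
$D(x_0)-D(x_1)$. If the value of this game is at most~$\theta$, take the
marginals of an optimal strategy of the second player. Otherwise, some random
circuit accepts every unsatisfiable string with probability at least $\theta$
higher than every satisfiable string. By Hoeffding's inequality, some
$O(s/\theta^2)$ samples of it estimate all $2^s$ acceptance probabilities
within~$\theta/3$. A threshold of these samples accepts exactly $\UNSAT_s$.
Thresholds are monotone, so this gives a nondeterministic circuit.
\end{proof}

\section{A Lower Bound for Approximate Kernels}\label{sec:main}

Both theorems follow from one composition. It is based on the following
hypergraph version of Ruzsa--Szemer\'edi graphs.

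\begin{definition}\label{def:system}
An \emph{$(n,t,r,w)$-system of rank $d$}, where $t=2^g\ge4$, $w\ge g$, and $r$ is
a power of two, consists of a set $V$ of $n$ vertices and, for every
$j\in\{0,1\}^g$, a set $I_j\subseteq V$ and a family $E_j$ of $r$ pairwise
disjoint $d$-element subsets of~$I_j$. We require:
\begin{description}
\item[S1] If $i\ne j$, then no member of $E_i$ is contained in $I_j$.
\item[S2] For every $u\in V$, some circuit of size at most $w$ decides, on
input~$j$, whether $u\in I_j$.
\end{description}
\end{definition}

We write $E=\bigcup_jE_j$. By S1, the families $E_j$ are disjoint, so
$|E|=tr\le n^d$. The next theorem says that a good approximation needs a query
whose length is proportional to~$|E|$.

\begin{theorem}[Composition theorem]\label{thm:comp}
There are absolute constants $\gamma,c_1>0$ with the following property. Fix
$d\ge2$ and a one-query algorithm for hypergraphs of rank~$d$. For every $s$ and
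every $(n,t,r,w)$-system of rank~$d$ there is an integer $N$ with
$n\le N\le n(s+w)^{c_1}$ such that, if on $N$-vertex hypergraphs the algorithm has
\[
\text{ratio at most }1+\gamma r/n
\qquad\text{and}\qquad
\text{query length }\ell\le\gamma\,tr,
\]
then $\UNSAT_s$ has a nondeterministic circuit of size $N^{O(1)}$. The exponent
depends only on $d$ and the algorithm.
\end{theorem}

The systems that we need are constructed in Section~\ref{sec:systems}.

\begin{proposition}\label{prop:systems}
The following systems exist.
\begin{enumerate}
\item For every $d\ge3$, a family of rank $d$ with $r\ge n/(4d\,8^d)$,
$tr\ge n^{d-o(1)}$, and $w=(\log n)^{O(1)}$.
\item For every integer $a\ge1$, a family of rank $2$ with
$r\ge n/(\log n)^{2a+2}$, $tr\ge n^{2-1/(a+1)-o(1)}$, and $w=(\log n)^{O(1)}$.
\item For every $\sigma\ge2$, a system of rank $2$ with $t=2^\sigma$,
$r\ge n/32$, $2^\sigma\le n\le\sigma^{O(\sigma)}$, and $w=\sigma^{O(1)}$.
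\end{enumerate}
For all large $x$, each family in parts 1 and 2 has a member with
$x\le n\le x^2$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $\eps_d=\gamma/(4d\,8^d)$, and suppose that the kernel exists for some
$\delta\in(0,1)$. Fix a large constant~$L$. For large~$s$, take a system from
part~1 with $s^L\le n\le s^{2L}$. Then $w\le s$, and hence
$N\le n^{1+2c_1/L}$. If $L$ is large enough, the query length is
$O(N^{d-\delta})\le n^{d-3\delta/4}\le\gamma tr$. The ratio is at most
$1+\gamma r/n$. By Theorem~\ref{thm:comp}, $\UNSAT_s$ has nondeterministic
circuits of size $s^{O(1)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graphs}]
We first consider \VC{}. For part~1, assume $\delta<1$, put
$a=\lceil2/\delta\rceil$ and $A=2a+3$, and repeat the preceding proof with part~2
of Proposition~\ref{prop:systems}. We have $tr\ge n^{2-\delta/2-o(1)}$, and
$(\log N)^{-A}\le\gamma r/n$ for large~$n$.

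For part~2, put $\eps=\gamma/32$. Use part~3 of the proposition with
$\sigma=\Theta(\log s)$ so large that $(s+w)^{c_1}\le t^{1/3}$. Then
$N\le nt^{1/3}$ and $\log N/\log\log N\le c_2\sigma$ for an absolute
constant~$c_2$. With $c=1/(3c_2)$, the query length is $O(nt^{2/3})$, which is at
most $\gamma tr$ for large~$s$. The resulting circuits have size
$N^{O(1)}=s^{O(\log\log s)}$.

Now consider \BDD{} with bound~$\Delta$. Given an $N$-vertex graph $G$, attach
$\Delta$ new leaves to each vertex. Every vertex cover of $G$ is a solution for
the new graph. Conversely, take a solution $S$ for the new graph and replace each
new leaf in it by its neighbor. The result is a vertex cover of~$G$, since an
endpoint of an uncovered edge would have degree at least $\Delta+1$ after
deleting~$S$. This cover has size at most $\min\{|S|,N\}$. Hence a kernel for
\BDD{}, run with $k=N$, gives a one-query algorithm for \VC{} with the same ratio
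and, up to a constant factor, the same size.
\end{proof}

The rest of this section proves Theorem~\ref{thm:comp}.

\subsection{The Composition}

We begin with the idea. Every vertex $u$ of the system becomes a gadget with two
mutually exclusive sides, a \emph{cloud} and a \emph{selector}. Every $e\in E$
carries a circuit~$x_e$, encoded on the clouds of its vertices. A few further
circuits determine an index~$i$, and the selectors are set up so that a large
independent set has to use most clouds of~$I_i$. By S1, only the circuits
on~$E_i$ then matter, and a good solution proves most of them satisfiable. The
query therefore has to depend on these circuits. A short query can do so only
for few of the $t$ matchings, so it reveals information about~$i$. But finding
$i$ is itself NP-hard.

Let $y=(y_{a,b})_{a\in[g],\,b\in\{0,1\}}$ and $x=(x_e)_{e\in E}$ be tuples of
strings of length~$s$. We say that $y$ \emph{selects} $i\in\{0,1\}^g$ if
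$y_{a,b}$ is satisfiable exactly when $b=i_a$. For $u\in V$, define the circuit
\[
\psi_u(j,z_1,\dots,z_g)\;=\;[u\notin I_j]\;\wedge\;\bigwedge_{a\in[g]}y_{a,j_a}(z_a).
\]
If $y$ selects~$i$, then $\psi_u$ is satisfiable if and only if $u\notin I_i$. By
S2, the circuits $\psi_u$ and $x_e$ have size at most some $S=(s+w)^{O(1)}$ with
$S\ge s+w$. Let $M$ and $\Gamma$ be given by Fact~\ref{fact:pcp} for this~$S$.

\begin{quote}
\textbf{Construction} of the hypergraph $H(y,x)$.
\begin{enumerate}
\item For each $u\in V$, create the cloud $C_u=\{u\}\times[M]\times[3]$ and make
each of its $M$ rows a clique.
\item For each $u\in V$, create the selector $L_u$, a copy of $\Gamma(\psi_u)$.
Join every vertex of $L_u$ to every vertex of~$C_u$ by an edge of size two.
\item For each $e=\{u_1,\dots,u_d\}\in E$, in a fixed order of its vertices, add
all edges $\{(u_1,v_1),\dots,(u_d,v_d)\}$ such that
$v_1,\dots,v_d\in[M]\times[3]$ and $v_1v_2$ is an edge of $\Gamma(x_e)$.
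\end{enumerate}
\end{quote}

This hypergraph has rank $d$ and $N=6nM$ vertices, which defines the number $N$
in Theorem~\ref{thm:comp}. With the system hard-wired, a circuit of size
$N^{O(1)}$ computes $H(y,x)$ from $(y,x)$.

We say that a vertex set \emph{certifies} $e\in E$ if it is a hitting set and its
complement has more than $(1-\eps_0/2)M$ vertices in $C_u$ for every $u\in e$.
This can be checked in polynomial time.

\subsection{Correctness}

\subsubsection{Solutions of the composed instance}

The first lemma justifies the word ``certifies''.

\begin{lemma}\label{lem:sound}
If some set certifies $e$, then $x_e$ is satisfiable.
\end{lemma}

\begin{proof}
Let $J$ be the complement of that set, and let $J_1,J_2\subseteq[M]\times[3]$
describe its intersections with $C_{u_1}$ and~$C_{u_2}$. Since $J$ meets all
clouds of~$e$, no edge of $\Gamma(x_e)$ joins a vertex of $J_1$ to a vertex
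of~$J_2$. Each of $J_1,J_2$ has at most one vertex per row, so more than
$(1-\eps_0)M$ rows meet both. In such a row they contain the same vertex,
because the row is a clique of $\Gamma(x_e)$. Thus $J_1\cap J_2$ is an
independent set of $\Gamma(x_e)$ with more than $(1-\eps_0)M$ vertices.
\end{proof}

\begin{lemma}\label{lem:complete}
Suppose that $y$ selects $i$ and that $x_e$ is unsatisfiable for exactly $b$
members $e$ of~$E_i$. Then a hitting set of $H=H(y,x)$ of size at most
$(1+\gamma r/n)\tau(H)$ certifies all but at most $(2/\eps_0)(b+6\gamma r)$
members of~$E_i$.
\end{lemma}

\begin{proof}
We first build an independent set of size $M(n-b)$.
\begin{itemize}
\item For $u\notin I_i$, take an independent set of size $M$ in~$L_u$.
\item For $e\in E_i$ with $x_e$ satisfiable, take the same independent set of
$\Gamma(x_e)$, of size~$M$, in all $d$ clouds of~$e$.
\item For $e\in E_i$ with $x_e$ unsatisfiable, leave one cloud of $e$ empty.
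\item In every other cloud $C_u$ with $u\in I_i$, take one vertex per row.
\end{itemize}
This set contains no edge from steps 1 and~2, and no edge created for a member
of~$E_i$. By S1, every $e\notin E_i$ has a vertex outside~$I_i$. The cloud of that
vertex is unused, so the set contains no edge created for $e$ either.

The complement $J$ of the given hitting set therefore satisfies
\[
|J|\;\ge\;N-\tau(H)-(\gamma r/n)N\;\ge\;Mn-M(b+6\gamma r).
\]
The set $J$ meets at most one side of each gadget $C_u\cup L_u$, so it has at
most $M$ vertices there. If $e\in E_i$ is not certified, then some $u\in e$ has
$|J\cap C_u|\le(1-\eps_0/2)M$. Since $u\in I_i$, the circuit $\psi_u$ is
unsatisfiable, and $|J\cap L_u|\le(1-\eps_0)M$. So this gadget falls short of $M$
by at least $\eps_0M/2$. The members of $E_i$ are disjoint, and the claim follows.
\end{proof}

\subsubsection{What the query reveals}

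Let $\eta$ be the largest power of two that is at most $\eps_0/1600$, and put
\[
\beta_1=\eta/100,\qquad \beta_0=\beta_1^2/2,\qquad \gamma=(\beta_0/10)^2,
\qquad \theta=1/(2g).
\]
Assume that the algorithm satisfies the hypothesis of Theorem~\ref{thm:comp}. On
$N$-vertex inputs, the triple $(y,\rho,Q)$ consists of $B=N^{O(1)}$ bits. Let
$\lambda=N^{O(1)}$ be a power of two that exceeds $(B+\log|E|)/\eta$ by a
sufficiently large constant factor.

Below we construct nondeterministic circuits whose size is bounded by a fixed
polynomial in $N$ and~$\lambda$. Let $Z=N^{O(1)}$ be this bound. Note that
$\lambda$ is chosen before~$Z$ and does not depend on it. Apply
Lemma~\ref{lem:minimax}. In its first case we are done, since $s,g\le N$. So
assume that there are $\mu_0,\mu_1$ with
\begin{equation}\label{eq:hard}
\mu_0(D)-\mu_1(D)\le\theta
\quad\text{for all nondeterministic circuits $D$ of size at most $Z$.}
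\end{equation}
We will derive a contradiction.

Each $e\in E$ receives a list $\Lambda_e$ of $\lambda$ strings. The first
$\eta\lambda$ entries are unsatisfiable and the others are satisfiable. The lists
will be chosen in Lemma~\ref{lem:much}. For fixed lists and fixed~$y$, consider
the following experiment. Choose $\xi\in[\lambda]^E$ uniformly, put
$x_e=\Lambda_e[\xi_e]$, and run the algorithm on $H(y,x)$. Let $F=(\rho,Q)$
consist of its coins and its query. For $j\in\{0,1\}^g$, define
\[
\dep_j(y)=\SD\bigl((e,\xi_e,F),\,(e,\xi',F)\bigr),
\]
where $e\in E_j$ and $\xi'\in[\lambda]$ are uniform and independent of everything
else. Equivalently, $\dep_j(y)$ is the average, over $e\in E_j$ and~$F$, of the
distance between the law of $\xi_e$ given $F$ and the uniform law.

A short query is almost independent of most matchings.

\begin{lemma}\label{lem:little}
For all lists and all $y$, at least $9/10$ of the indices $j$ satisfy
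$\dep_j(y)\le\beta_0$.
\end{lemma}

\begin{proof}
The $\xi_e$ are independent of each other and of~$\rho$. Writing $\mathrm I$ for
mutual information, we get
\[
\sum_{e\in E}\mathrm I(\xi_e;F)\le\mathrm I(\xi;F)=\mathrm I(\xi;Q\mid\rho)\le\ell.
\]
By the inequalities of Pinsker and Jensen, the average of $\dep_j(y)$ over $j$ is
at most $\sqrt{\ell/(tr)}\le\sqrt\gamma=\beta_0/10$. Now apply Markov's
inequality.
\end{proof}

On the other hand, the query has to depend on the selected matching. This is the
central step of the proof.

\begin{lemma}\label{lem:much}
The lists can be chosen such that $\dep_i(y)\ge\beta_1$ whenever $y$ selects~$i$.
\end{lemma}

\begin{proof}
We define a family of tests, choose lists on which none of these tests
distinguishes well, and then show that a violation of the lemma yields a test
that does.

\emph{The tests.}
A test is a tuple $(e,y,\rho,Q,\kappa)$, where $\kappa$ is an integer with
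$|\kappa|\le|E|\log\lambda+2$. For a string $x^*$ of length~$s$, let $h(x^*)$ be
the number of $(\xi_{e'})_{e'\ne e}$ with the following property. If we put
$x_e=x^*$ and $x_{e'}=\Lambda_{e'}[\xi_{e'}]$ for $e'\ne e$, then the algorithm,
run on $H(y,x)$ with coins~$\rho$, asks the query $Q$ and outputs a set that does
not certify~$e$.

The answer to $Q$ is a fixed string and can be hard-wired. Hence a circuit of
size polynomial in $N$ and $\lambda$ checks this property. Fact~\ref{fact:gs}
gives a nondeterministic circuit $D$ of size at most $Z$ that accepts $x^*$ if
$h(x^*)\ge2^\kappa$ and rejects it if $h(x^*)\le2^{\kappa-1}$. We choose $D$ as a
function of the test and of the lists \emph{other than}~$\Lambda_e$.

\emph{The lists.}
Draw all entries independently, the first $\eta\lambda$ of each list from $\mu_0$
and the others from~$\mu_1$. Fix a test and condition on the lists other
than~$\Lambda_e$. This fixes~$D$. By Hoeffding's inequality, with probability at
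least $1-4\exp(-\eta\lambda/50)$, the fractions of unsatisfiable and of
satisfiable entries of $\Lambda_e$ that $D$ accepts are within $1/10$ of
$\mu_0(D)$ and $\mu_1(D)$, respectively. There are $O(2^B|E|^2\log\lambda)$
tests. By the choice of~$\lambda$, there are lists for which this holds for all
tests at once. Fix such lists. Since $\theta\le1/4$, inequality~\eqref{eq:hard}
implies:
\begin{itemize}
\item[$(*)$] No test accepts at least $9/10$ of the unsatisfiable entries of its
list $\Lambda_e$ and at most $1/10$ of the satisfiable ones.
\end{itemize}

\emph{A violation.}
Suppose that $y$ selects $i$ and that $\dep_i(y)<\beta_1$. The expected number of
$e\in E_i$ with $x_e$ unsatisfiable is~$\eta r$. By Lemma~\ref{lem:complete}, the
probability that the output fails to certify a uniformly random $e\in E_i$ is at
most
\[
\frac2{\eps_0}(\eta+6\gamma)+\frac1{400}\le\frac{4\eta}{\eps_0}+\frac1{400}
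\le\frac1{200}.
\]
By averaging, there are $e\in E_i$ and a value $(\rho,Q)$ of $F$ of positive
probability such that, conditioned on this value,
\begin{itemize}
\item[(a)] the law of $\xi_e$ has distance less than $2\beta_1$ from uniform, and
\item[(b)] the output fails to certify $e$ with probability less than $1/100$.
\end{itemize}
For $p\in[\lambda]$, let $q_p$ be the number of $\xi$ with $\xi_e=p$ that lead to
the query $Q$ under the coins~$\rho$. Let $\bar q$ be the average of the~$q_p$,
so that $1/\lambda\le\bar q\le\lambda^{|E|}$. Choose $\kappa$ with
$\bar q/4<2^\kappa\le\bar q/2$, and consider the test $(e,y,\rho,Q,\kappa)$.

By (a), we have $\sum_p|q_p-\bar q|<4\beta_1\lambda\bar q$. Hence fewer than
$8\beta_1\lambda<\eta\lambda/10$ indices $p$ satisfy $q_p<\bar q/2$. If
$\Lambda_e[p]$ is unsatisfiable, then $h(\Lambda_e[p])=q_p$ by
Lemma~\ref{lem:sound}. So the test accepts at least $9/10$ of the unsatisfiable
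entries.

By (b), we have $\sum_ph(\Lambda_e[p])<\lambda\bar q/100$. Hence fewer than
$8\lambda/100\le(1-\eta)\lambda/10$ indices $p$ satisfy
$h(\Lambda_e[p])>\bar q/8$. Since $\bar q/8<2^{\kappa-1}$, the test rejects all
other entries. So it accepts at most $1/10$ of the satisfiable entries. This
contradicts~$(*)$.
\end{proof}

\subsubsection{Recovering the selection}

Fix the lists of Lemma~\ref{lem:much}. The two distributions in the definition of
$\dep_j(y)$ are sampled by circuits of size polynomial in $N$ and~$\lambda$, and
these circuits can be computed from $(y,j)$ within the same bound. Sampling $F$
does not require the answer to the query. By Fact~\ref{fact:sd}, there is a
nondeterministic circuit $D^*$ of size at most $Z$ that accepts $(y,j)$ if
$\dep_j(y)\le\beta_0$ and rejects it if $\dep_j(y)\ge\beta_1$.

For $0\le a\le g$, define a distribution $P_a$ on pairs $(y,j)$. Choose $j$
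uniformly. Draw $y_{1,j_1},\dots,y_{a,j_a}$ from~$\mu_1$ and all other entries of
$y$ from~$\mu_0$, independently.

Under $P_0$, the index $j$ is independent of~$y$. So $D^*$ accepts with
probability at least $9/10$, by Lemma~\ref{lem:little}. Under $P_g$, the tuple
$y$ selects~$j$. So $D^*$ never accepts, by Lemma~\ref{lem:much}. Hence, for
some~$a$, the acceptance probability drops by at least $9/(10g)$ from $P_{a-1}$
to~$P_a$.

These two distributions differ only in that $y_{a,j_a}$ is drawn from $\mu_0$ in
the first and from $\mu_1$ in the second. By averaging, we can fix $j$ and all
other entries of $y$ so that the drop is preserved. This turns $D^*$ into a
nondeterministic circuit $D$ of size at most $Z$ with
$\mu_0(D)-\mu_1(D)\ge9/(10g)>\theta$. This contradicts~\eqref{eq:hard} and proves
Theorem~\ref{thm:comp}.\qed

\section{Dense Systems of Induced Matchings}\label{sec:systems}

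It remains to prove Proposition~\ref{prop:systems}. In each construction we find
a lower bound on the size of all matchings and then discard edges to reach a
common power of two. This loses at most a factor of~$2$ in the bound.

\subsection{Systems of Rank Two}

The following lemma is a modular version of the construction of Fischer et
al.~\cite{FLNRRS02}. It can be read as an equality test. Two parties hold $\zeta$
and $\zeta+c(x)$, neither of which reveals anything about~$x$. Nevertheless, they
can both accept a candidate $x'$ only if $x'=x$.

\begin{lemma}\label{lem:equality}
For every $\sigma$ there are an integer $D$ with $\sigma\le D=O(\sigma)$ and, for
each $x\in\{0,1\}^\sigma$, an element $c(x)$ and subsets
$\mathcal A(x),\mathcal B(x)$ of $G_\sigma=\Z_D^D$ such that:
\begin{enumerate}
\item $\mathcal B(x)=\mathcal A(x)+c(x)$ and $|\mathcal A(x)|=|G_\sigma|/8$.
\item If $\zeta\in\mathcal A(x')$ and $\zeta+c(x)\in\mathcal B(x')$, then $x=x'$.
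\item Circuits of size $\sigma^{O(1)}$ decide, given $\zeta$ and~$x$, whether
$\zeta\in\mathcal A(x)$ and whether $\zeta\in\mathcal B(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Gilbert--Varshamov bound, there is a binary linear code of
dimension~$\sigma$, length $W=O(\sigma)$ divisible by~$4$, and distance at least
$W/4$. Put $D=2W$, and let $c(x)\in\{0,1\}^D$ be the codeword of $x$ followed by
its complement. Over the integers, $\langle c(x),c(x)\rangle=W$ and
$0\le\langle c(x),c(x')\rangle\le3W/4$ for $x\ne x'$. Define
\[
\mathcal A(x)=\{\zeta:\langle\zeta,c(x)\rangle\bmod D\in[0,W/4)\},\qquad
\mathcal B(x)=\{\zeta:(\langle\zeta,c(x)\rangle-W)\bmod D\in[0,W/4)\}.
\]
Properties 1 and 3 are immediate. Under the hypothesis of property~2, the number
$\langle c(x),c(x')\rangle-W$ is congruent modulo $2W$ to an integer of absolute
value less than $W/4$. If $x\ne x'$, this number lies in $[-W,-W/4]$, so this is
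impossible.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:systems}, part 3]
Let $V$ consist of a left and a right copy of~$G_\sigma$. For
$j\in\{0,1\}^\sigma$, let $I_j$ consist of $\mathcal A(j)$ on the left and
$\mathcal B(j)$ on the right. Let $E_j$ join each $\zeta\in\mathcal A(j)$ on the
left to $\zeta+c(j)$ on the right. These are $n/16$ disjoint edges, and
Lemma~\ref{lem:equality} gives S1 and~S2.
\end{proof}

Part~2 uses strict convexity, as in~\cite{Beh46,AMS13}.

\begin{proof}[Proof of Proposition~\ref{prop:systems}, part 2]
For large~$m$, let $K$ be a power of two with $m^a\le K<2m^a$, and put $P=2mK$
and $R=mK^2$. The indices are the vectors in $\{0,\dots,K-1\}^m$. Let $V$ consist
of two copies of $\{0,\dots,P-1\}^m\times\Z_R$. A left vertex $(z,\nu)$ belongs to
$I_j$ if $2\langle z,j\rangle-\nu\equiv0\pmod R$. A right vertex $(z,\nu)$ belongs
to $I_j$ if $2\langle z,j\rangle-\nu\equiv\|j\|^2\pmod R$. For each
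$z\in\{0,\dots,P-K\}^m$, the matching $E_i$ joins the left vertex
$(z,2\langle z,i\rangle)$ to the right vertex
$(z+i,\,2\langle z,i\rangle+\|i\|^2)$. Both lie in~$I_i$.

If both lie in~$I_j$, then subtracting the two congruences gives
$\|i-j\|^2\equiv0\pmod R$. Since $\|i-j\|^2<R$, we get $i=j$. This proves S1, and
S2 holds with $w=m^{O(1)}$. Each matching has at least $P^m/2=n/(4R)$ edges, and
$R\le4m^{2a+1}$. Finally, $\log n=(a+1+o(1))\,m\log m$ and
$\log t=(a+o(1))\,m\log m$. The stated bounds and the claim on the available
values of $n$ follow.
\end{proof}

\subsection{Systems of Higher Rank}

We now prove part~1. Again we start with the idea. An edge of $E_i$ has the form
$(z+i_1,\dots,z+i_{d-1},z)$ for integer vectors $z$ and~$i_a$. Each vertex checks
that a certain inner product with $j$ is not unusually large. By convexity, this
forces $j$ to be close to~$i$, and a short checksum then forces $j=i$.

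The difficulty is that a shifted box differs from the original box near its
boundary, so the edges of $E_i$ would cover only a small fraction of the
vertices. We repair the boundary of each part on a few coordinates. The vertices
in all \emph{other} parts know these coordinates. Since $d\ge3$, there are two
such parts, and they use Lemma~\ref{lem:equality} to check that $j$ agrees with
$i$ there. The strings in these checks are short, so the checks add little to
$\log n$.

\subsubsection{The construction}

For large~$m$, let $K$ be a power of two with $m^{1/5}/2<K\le m^{1/5}$, and put
\[
P=K\lceil\log^3m\rceil,\qquad \Theta=2d^2KP\sqrt m,\qquad
R=\lceil4d\,\Theta\rceil,\qquad f=4dm/\log^3m.
\]
An index is a tuple $j=(j_1,\dots,j_{d-1})$ of vectors in $\{0,\dots,K-1\}^m$.
Thus $t=K^{(d-1)m}$. We also regard $j$ as a single vector with $(d-1)m$ entries.
Put $j_d=0$. Define weights by $\omega_a(j)=j_a$ for $a<d$ and
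$\omega_d(j)=-\sum_{a<d}j_a$. They satisfy $\sum_{a\in[d]}\omega_a(j)=0$.

\paragraph{Keys.}
Fix a prime $\pi$ with $dm<\pi\le2dm$. The \emph{checksum} of $j$ consists of the
$R$ sums $\sum_\nu j[\nu]\,\nu^{\,h}\bmod\pi$ for $0\le h<R$, where $j[\nu]$ is
the $\nu$-th entry of~$j$. By the Vandermonde determinant, two indices that have
the same checksum and differ in at most $R$ entries are equal.

For $\Phi\subseteq[m]$ with $|\Phi|\le f$, let $\key(\Phi,j)$ list $\|j\|^2$, the
checksum of~$j$, and the entries $j_{a,p}$ for $a<d$ and $p\in\Phi$. We have
$R=O(m^{9/10}\log^3m)$, so all keys can be padded to a common length
$\sigma=O(m/\log^2m)$. For $|\Phi|>f$, let the key be the all-zero string. We use
Lemma~\ref{lem:equality} with this~$\sigma$. Note that $\log|G_\sigma|=o(m)$.

\paragraph{Vertices.}
A \emph{flag of type} $b\in[d]$ is a pair $(b,v)$ with $v\in\{1,\dots,K\}$. Let
$\Sigma_a$ consist of the numbers $0,\dots,P+K-1$ and all flags of types other
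than~$a$. Then $|\Sigma_a|=P+dK$. The set $V$ is the disjoint union of the parts
\[
V_a=\Sigma_a^m\times G_\sigma^d\qquad(a\in[d]).
\]
Let $u=(u_1,\dots,u_m;\zeta_1,\dots,\zeta_d)\in V_a$. For $b\ne a$, let
$\Phi_b(u)$ be the set of positions $p$ at which $u_p$ is a flag of type~$b$.
With $\mu=(P+K-1)/2$, define the \emph{score}
\[
S_a(u,j)=\sum_{p\,:\,u_p\text{ is a number}}(u_p-\mu)\,\omega_a(j)_p .
\]
We read the names of parts and types modulo~$d$. The vertex $u$ belongs to $I_j$
if the following three conditions hold.
\begin{description}
\item[I1] $|S_a(u,j)|\le\Theta$.
\item[I2] $|\Phi_b(u)|\le f$ for all $b\ne a$.
\item[I3] $\zeta_{a-1}\in\mathcal A\bigl(\key(\Phi_{a-1}(u),j)\bigr)$ and
$\zeta_{a-2}\in\mathcal B\bigl(\key(\Phi_{a-2}(u),j)\bigr)$.
\end{description}
Condition I3 is well defined because $d\ge3$ implies that $a-1$ and $a-2$ differ
from~$a$. Property S2 holds with $w=m^{O(1)}$.

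\paragraph{Edges.}
Let $\Sigma$ consist of the numbers $0,\dots,P-1$ and all $dK$ flags. A
\emph{seed} is an element $(z;\zeta_1,\dots,\zeta_d)$ of
$\Sigma^m\times G_\sigma^d$. Let $\Phi_b$ be the set of positions at which $z$
has a flag of type~$b$. An index $i$ and a seed determine one vertex
$u^a\in V_a$ in each part, as follows. The entry $u^a_p$ is
\begin{itemize}
\item $z_p+i_{a,p}$, if $z_p$ is a number;
\item $z_p$, if $z_p$ is a flag of a type other than $a$;
\item the $v$-th of the $K$ numbers in
$\{0,\dots,P+K-1\}\setminus\{i_{a,p},\dots,i_{a,p}+P-1\}$, if $z_p=(a,v)$.
\end{itemize}
The $b$-th group component of $u^a$ is $\zeta_b+c(\key(\Phi_b,i))$ if $a=b+2$,
and it is $\zeta_b$ otherwise. Note that $\Phi_b(u^a)=\Phi_b$ for $b\ne a$. Let
$E_i$ consist of those sets $\{u^1,\dots,u^d\}$ that are contained in~$I_i$.

\subsubsection{Size and correctness}

\begin{lemma}\label{lem:size}
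Each $E_i$ is a matching with at least $n/(2d\,8^d)$ edges.
\end{lemma}

\begin{proof}
Fix $i$ and~$a$. The map $z_p\mapsto u^a_p$ is a bijection from $\Sigma$
to~$\Sigma_a$. Once $z$ is known, the group components are only translated. So
the map from seeds to $V_a$ is a bijection. In particular, different seeds give
disjoint sets, there are $n/d$ seeds, and a uniform seed gives a uniform
$u^a\in V_a$.

The score $S_a(u^a,i)$ is then a sum of $m$ independent terms, each of mean zero
and of absolute value at most $dKP$. By Chebyshev's inequality, I1 fails for
$u^a$ with probability at most $1/(4d^2)$. The expected size of $\Phi_b$ is
$mK/(P+dK)\le m/\log^3m$. By Markov's inequality, $|\Phi_b|>f$ has probability at
most $1/(4d)$. Hence I1 and I2 hold for all $d$ vertices with probability at
least $1/2$.

These two conditions depend only on~$z$. Given~$z$, condition I3 holds for all
$d$ vertices if and only if $\zeta_b\in\mathcal A(\key(\Phi_b,i))$ for every~$b$.
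This has probability~$8^{-d}$.
\end{proof}

\begin{lemma}\label{lem:induced}
If an edge $\{u^1,\dots,u^d\}\in E_i$ is contained in~$I_j$, then $i=j$.
\end{lemma}

\begin{proof}
Let $(z;\zeta_1,\dots,\zeta_d)$ be the seed of the edge, and let $b\in[d]$.
Condition I3 for $u^{b+1}$ and $u^{b+2}$ says that
\[
\zeta_b\in\mathcal A(\key(\Phi_b,j))\quad\text{and}\quad
\zeta_b+c(\key(\Phi_b,i))\in\mathcal B(\key(\Phi_b,j)).
\]
By Lemma~\ref{lem:equality}, the two keys are equal, and $|\Phi_b|\le f$ by~I2.
Thus $i$ and $j$ have the same norm and the same checksum, and they agree at
every position $p$ at which $z_p$ is a flag.

Now consider $\sum_a\bigl(S_a(u^a,j)-S_a(u^a,i)\bigr)$. A position at which $z_p$
is a flag contributes~$0$, because the weights of $i$ and $j$ agree there. The
weights sum to zero and $i_d=0$, so every other position $p$ contributes
\[
\sum_{a\in[d]}(z_p+i_{a,p}-\mu)\bigl(\omega_a(j)_p-\omega_a(i)_p\bigr)
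=\sum_{a<d}i_{a,p}\,(j_{a,p}-i_{a,p}).
\]
The right-hand side also vanishes at the flagged positions. Therefore the total
is $\langle i,j-i\rangle$, which equals $-\|i-j\|^2/2$ because $\|i\|=\|j\|$. The
edge lies in both $I_i$ and~$I_j$, so I1 bounds the absolute value of the total
by $2d\,\Theta$. Hence $\|i-j\|^2\le R$, and $i$ and $j$ differ in at most $R$
entries. Since their checksums agree, $i=j$.
\end{proof}

Lemma~\ref{lem:induced} gives S1, and Lemma~\ref{lem:size} allows us to take
$r\ge n/(4d\,8^d)$. Moreover,
\[
\log n=m\log(P+dK)+o(m)=(1+o(1))\,m\log K=(1/5+o(1))\,m\log m .
\]
It follows that $t=n^{d-1-o(1)}$ and $w=(\log n)^{O(1)}$, and that for every large
$x$ some $m$ gives $x\le n\le x^2$. This completes the proof of
Proposition~\ref{prop:systems}, and with it the proofs of Theorems~\ref{thm:main}
and~\ref{thm:graphs}.

\section{Conclusion}

For $d\ge3$, allowing a small constant loss does not lower the size exponent of
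\HS{} kernels, unless \collapse. The proof does not rely on the kernel preserving
the optimum. It uses only that the reduction algorithm must commit to its output
before it can know which part of the input matters.

Three questions remain. First, our constant $\eps_d$ is small, and we have not
determined the size exponent for ratios between $1+\eps_d$ and~$d$. Second, the
argument does not extend to adaptive protocols: on our instances, a first query
can identify the selected matching and a second one can solve it. Third, the
tight bound for \VC{} and \BDD{} at a fixed ratio is open. By
Theorem~\ref{thm:comp}, it would follow from a sufficiently dense sequence of
systems of rank two with $r=\Omega(n)$, $t=n^{1-o(1)}$, and $w=n^{o(1)}$. Such
systems would be nearly complete Ruzsa--Szemer\'edi graphs with matchings of
linear size; see~\cite{FHS17} for that problem.

\end{document}
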